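# Smooth Lagrangian torus fibrations and SYZ duality for Calabi–Yau hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct $C^\infty$ Lagrangian torus fibrations $X\to S^n$ on smooth Calabi–Yau hypersurfaces of Batyrev type, in every dimension $n\ge2$ and every ambient Kähler class. The critical set has codimension four, the discriminant has codimension two, and there is a smooth Lagrangian section. Mirror hypersurfaces carry dual fibrations. In particular, every smooth quintic threefold, with any Kähler form, has a $C^\infty$ Lagrangian fibration with trivalent discriminant and with the singular fibres of Gross and Ruan.

## 1. Introduction

### 1.1 Previous results

Ruan [R1] constructed dual Lagrangian torus fibrations on generic quintic threefolds near the large complex limit and on their mirrors. The discriminant is a trivalent graph, and the singular fibres have three types:

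- **I:** a circle times a pinched 2-torus;
- **II** (negative): $S^1\times T^2$, with the circles over a theta graph in $T^2$ collapsed;
- **III** (positive): $T^2\times S^1$, with one 2-torus collapsed.

His maps are only piecewise smooth. He left open whether type II can occur in a $C^\infty$ Lagrangian fibration [R1, §6]. He later treated Batyrev threefolds, again without reaching $C^\infty$ [R2].

Zharkov [Z] and Gross [G] constructed topological fibrations. Castaño-Bernard and Matessi [CM] constructed Lagrangian fibrations on symplectic manifolds homeomorphic to the quintic and its mirror. Near negative vertices their maps are piecewise smooth, with discriminant of codimension one. Evans and Mauri [EM] gave a continuous local model of the negative vertex with discriminant of codimension two.

The strongest global statement I know in higher dimensions was announced by Ruddat in June 2026 [Ru]; I understand it to be joint work with Mak, Matessi and Zharkov. For Calabi–Yau hypersurfaces in toric Fano manifolds, it gives a Lagrangian fibration over a sphere, with discriminant of codimension two, critical set of codimension four, and Lagrangian skeleta as singular fibres. The map is a smooth torus bundle away from the discriminant. I know this work only through its announcement, which as far as I know does not assert smoothness along the critical set.

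In another direction, maximal degenerations have Lagrangian [FP] and special Lagrangian [L, BL] torus fibrations on regions of almost full volume. These results do not treat singular fibres.

### 1.2 Setting

Let $M,N$ be dual lattices of rank $n+1\ge3$. Let $\Delta\subset M_{\mathbb R}$ be reflexive, with dual $\Delta^\vee=\{y:\langle\Delta,y\rangle\ge-1\}$. Choose $A\subset\partial\Delta\cap M$, $A^\vee\subset\partial\Delta^\vee\cap N$, and simple polytopes
$$P=\{p: L_v(p):=\langle p,v\rangle+\kappa_v\ge0,\ v\in A^\vee\},\qquad P^\vee=\{y:\langle m,y\rangle+\nu_m\ge0,\ m\in A\}.$$
We require that every inequality defines a facet, and that the normal fans refine the fans over the faces of $\Delta^\vee$ and $\Delta$ respectively. These fans give triangulations $\mathcal S$ of $\partial\Delta^\vee$ and $\mathcal T$ of $\partial\Delta$. We identify simplices with their vertex sets.

A *polar pair* is a pair of nonempty simplices $I\in\mathcal S$, $\sigma\in\mathcal T$ with $\langle m,v\rangle=-1$ for all $m\in\sigma$, $v\in I$.

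Let $\mathbb P$ be the toric orbifold of $P$, with the Kähler class given by $P$. We assume that the general anticanonical hypersurface misses its singular locus:

**(U)** A simplex $I\in\mathcal S$ is part of a basis of $N$, unless the face of $\Delta$ dual to $I$ is a vertex.

Let $X\subset\mathbb P$ be any smooth anticanonical hypersurface missing the singular locus. Let $\omega$ be any Kähler form on $X$ in the restricted class, for instance the Ricci-flat one. In Theorem 1, $P^\vee$ is an auxiliary choice. One always exists: take for $A$ the vertices of $\Delta$, and take $\nu$ generic near $(1,\dots,1)$.

Put $T=N_{\mathbb R}/2\pi N$ and $\theta_m=\langle m,\theta\rangle$. Let $T_I\subset T$ be the subtorus generated by $I$. Let $T_\sigma=\{\theta:\theta_m=0\text{ for all }m\in\sigma\}$.

On $\mathbb T^l=(\mathbb R/2\pi\mathbb Z)^{l+1}/\text{diagonal}$, consider the Kuramoto flow [K]
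$$\dot\theta_j=\frac1{l+1}\sum_m\sin(\theta_m-\theta_j).$$
Let $K_l\subset\mathbb T^l$ be the set of points whose orbit does not converge to $0$. We shall see that $K_1$ is a point and that $K_2$ is a theta graph whose complement is a disc.

### 1.3 Results

**Theorem 1.** Assume (U). There are a $C^\infty$ map $f:X\to S^n$ and a regular cell decomposition of $S^n$ with the following properties. The cells $C_{I,\sigma}$ are indexed by the polar pairs and have dimension $n+2-|I|-|\sigma|$.

1. The critical set $Z$ of $f$ is a finite union of closed symplectic submanifolds of real codimension four. The fibres of $f|_{X\setminus Z}$ are Lagrangian, and $f$ has a smooth Lagrangian section.
2. The discriminant $\Gamma=f(Z)$ is the union of the cells with $|I|,|\sigma|\ge2$. It has pure dimension $n-2$. The fibres over its complement are $n$-tori.
3. Over the open $(n-2)$-cells of $\Gamma$, the critical points are nondegenerate, of focus–focus type.
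4. Let $b$ lie in the open cell $C^\circ_{I,\sigma}\subset\Gamma$, with $|I|=k+1$ and $|\sigma|=l+1$. Put $X_b=f^{-1}(b)$. Then $X_b\setminus Z\cong T_\sigma\times\mathbb R^l$, and $X_b\cap Z$ is a finite union of isotropic submanifolds of dimension at most $n-k-1$.
5. Suppose also that $k=1$ or $l=1$, and fix $v\in I$. Then $X_b$ is homeomorphic to the $n$-torus $T/T_{\{v\}}$ with each $T_I$-orbit over $K_l$ collapsed to a point. Here $T/T_{\{v\}}\to\mathbb T^l$ is given by $(\theta_m)_{m\in\sigma}$.

**Theorem 2.** Suppose that $P^\vee$ also satisfies (U), and let $f^\vee:X^\vee\to S^n$ be the fibration of the mirror hypersurface. There is a homeomorphism of the bases taking each $C_{I,\sigma}$ to $C^\vee_{\sigma,I}$. It identifies the discriminants and exchanges $k$ and $l$. Over the complements of the discriminants it makes $f$ and $f^\vee$ dual torus bundles.

**Corollary 3.**

(a) Theorems 1 and 2 apply to every smooth hypersurface of degree $n+2$ in $\mathbb{CP}^{n+1}$, $n\ge3$, with any Kähler form, and a suitable smooth Batyrev mirror.

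(b) Let $n=3$, and let $A,A^\vee$ contain all lattice points of the 2-skeleta. Then both theorems apply, for every reflexive $\Delta$. The discriminant is a trivalent graph. The fibres have type I over its edges and type II or III over its vertices, and duality exchanges II and III.

The main new point is that $f$ is $C^\infty$ everywhere while remaining a submersion outside codimension four. To my knowledge this is new even for the quintic, and even locally at a negative vertex. It answers Ruan's question. We also do not need $\mathbb P$ to be Fano or smooth, so the mirror quintic and its higher-dimensional analogues are included.

We do not claim that the fibres are special Lagrangian. The critical points over the $(n-3)$-skeleton of $\Gamma$ are degenerate.

**Method and credit.** We deform $X$ through symplectic hypersurfaces $X_t\subset\mathbb P$, and take the limit of the moment map along symplectic parallel transport. Near a singular fibre, rescaled transport is an explicit Liouville flow. The limit map is a smooth submersion off $Z$, and §§6–7 make it smooth along $Z$.

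Transport in a degeneration is Ruan's idea. Cutting off monomials goes back to Mikhalkin [M] and Abouzaid [Ab]. Obtaining singular fibres as Liouville skeleta is due to Evans and Mauri. As I recall, the work announced in [Ru] also combines modified coefficients with Liouville flows. The combinatorics of polar pairs is that of Haase and Zharkov [HZ].

## 2. The base

Write $\partial_m$ for the derivative on $M_{\mathbb R}$ in the direction $m$. Put $P_I=\{p\in P:L_v(p)=0\text{ for }v\in I\}$. We may change $\nu$ as long as $\mathcal T$ is unchanged. In particular, we may add a positive constant to $\nu$, perturb it, and rescale it.

**Lemma 4.** After such a change, there are $\epsilon_1>0$, smooth functions $x_m$ ($m\in A$), and a smooth convex function $\varphi$, all defined near $P$, with the following properties on $P$. Put $\ell_m=\partial_m\varphi-\nu_m$.

(a) $\max_m x_m>3\epsilon_1$ on $\partial P$, and $\ell_m\le x_m$ everywhere.

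(b) The set $\{m:x_m(p)\ge\epsilon_1\}$ is empty or a simplex of $\mathcal T$.

(c) If $x_m(p)\ge\epsilon_1$, then near $p$ we have $\ell_m=x_m$ and $\partial_mx_j=\delta_{mj}$ for all $j\in A$. Moreover $L_v(p)>\epsilon_1/2$ whenever $\langle m,v\rangle\ne-1$.

*Proof.* For small $\epsilon_0>0$, the polytope $P'=\{L_v\ge\epsilon_0\text{ for all }v\}$ has the same normal fan as $P$. Comparing support functions gives $P=P'+\epsilon_0\Delta$. Consider the nonempty polyhedra
$$\Pi(p)=\Big\{x\in\mathbb R_{\ge0}^A:\ p-\sum x_mm\in P'\Big\}.$$
Their edge directions lie in a finite set $\mathcal E=-\mathcal E$ independent of $p$. Add a large constant to $\nu$ and perturb it. Then $\nu>0$, and for $e\in\mathcal E$ we have $\nu\cdot e\ne0$, with $\nu\cdot e>0$ whenever $\sum e_m>0$.

The function $\nu\cdot x$ has a unique minimizer $x(p)$ on $\Pi(p)$, which is continuous and piecewise linear in $p$. By the condition on edges, $x(p)$ also minimizes $\sum x_m$. Multiply $\nu$ by a large constant. Then, for $p$ in a bounded convex neighbourhood of $P$, the point $x(p)$ also minimizes $\sum(\nu_mx_m+x_m^2/2)$. The minimum value $\varphi(p)$ is convex in $p$.

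By complementary slackness, the facets of $P^\vee$ indexed by the support of $x(p)$ have a common point. So this support is empty or a simplex of $\mathcal T$.

For $s>0$, increasing the $m$-th coordinate of $x(p)$ by $s$ gives a point of $\Pi(p+sm)$. Hence $\ell_m\le x_m$ almost everywhere. If $x_m(p)>0$ and $|s|<x_m(p)$, this point has the same active constraints as $x(p)$, so it equals $x(p+sm)$. Thus $\ell_m=x_m$ and $\partial_mx_j=\delta_{mj}$ on $\{x_m>0\}$.

For $p\in P$ we have $\sum x_m\le\epsilon_0$, and
$$L_v(p)\ge\Big(\epsilon_0-\sum x_m\Big)+\sum x_m(\langle m,v\rangle+1).$$
So $L_v\ge x_m$ if $\langle m,v\rangle\neq-1$. On $\partial P$ we get $\sum x_m=\epsilon_0$, hence $\max x_m\ge\epsilon_0/(n+1)$. Put $\epsilon_1=\epsilon_0/(4n+4)$, and convolve $\varphi$ and all $x_m$ with one mollifier of small support. ∎

Define
$$C_{I,\sigma}=\{p\in P_I: x_m(p)=\max_jx_j(p)\text{ for all }m\in\sigma\}.$$

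**Lemma 5.** The set $C_{I,\sigma}$ is nonempty exactly for polar pairs. These sets are the closed cells of a regular cell decomposition of $\partial P$, and $\dim C_{I,\sigma}=n+2-|I|-|\sigma|$.

*Proof.* By Lemma 4, nonemptiness implies polarity. Fix $m_0\in\sigma$. The forms $dL_v$ ($v\in I$) and $d(x_m-x_{m_0})$ ($m\in\sigma\setminus\{m_0\}$) are independent along $C_{I,\sigma}$, as one sees by evaluating them on the vectors $m-m_0$. So $C_{I,\sigma}$ is a compact manifold with corners of the stated dimension. Its boundary is the union of the sets indexed by larger pairs.

Define $C^\epsilon_{I,\sigma}$ in the same way from the functions
$$\ell^\epsilon_m=\ell_m+\epsilon\sum_v(\langle m,v\rangle+1)\log L_v .$$
For small $\epsilon\ge0$, Lemma 4 shows that $\ell_m^\epsilon$ can be maximal on $\partial P$ only where $x_m>2\epsilon_1$. There it is a smooth, $C^1$-small perturbation of $x_m$. By transversality, $C^\epsilon_{I,\sigma}$ is homeomorphic to $C_{I,\sigma}$.

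For $\epsilon>0$, the gradient of $\varphi+\epsilon\sum_{v\notin I}L_v(\log L_v-1)$ is a diffeomorphism $P_I^\circ\to N_{\mathbb R}/\operatorname{span}I$. It maps the interior of $C^\epsilon_{I,\sigma}$ onto the set where, among the $m$ polar to $I$, the quantity $\langle m,y\rangle-\nu_m$ is maximal exactly on $\sigma$. This is a relatively open convex polyhedron. For a polar pair it is nonempty: take $-y$ in the interior of the face of $P^\vee$ indexed by $\sigma$.

Finally, a compact manifold with interior homeomorphic to $\mathbb R^d$ is a closed ball. Indeed, its boundary is a homotopy sphere, hence a sphere by the topological Poincaré theorem. The generalized Schoenflies theorem then applies to a parallel copy of the boundary. ∎

Let $\Gamma\subset\partial P$ be the union of the cells with $|I|,|\sigma|\ge2$. It has pure dimension $n-2$.

## 3. A family of symplectic hypersurfaces

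### 3.1 Sections and parallel transport

Use action-angle coordinates $(p,\theta)$ on $\mathbb P$, with symplectic form $dp\wedge d\theta$, and put $e_m=e^{i\theta_m}$. Near a point over $P_I^\circ$ there are standard coordinates: complex $z_v$ ($v\in I$) with $|z_v|^2=L_v$, and action-angle coordinates along the stratum. At singular points these are orbifold charts.

Call a function $F$ on the open orbit a *section* if, in each such chart, $F/e_{m_0}$ extends smoothly for $m_0\in M$ with $\langle m_0,I\rangle=-1$. Its zero set in $\mathbb P$ is then well defined. Examples are
$$\rho=\prod_vL_v^{1/2}\qquad\text{and}\qquad\rho_me_m,\quad\text{where }\rho_m=\prod_vL_v^{(\langle m,v\rangle+1)/2}.$$
In a chart, these are $\prod_{v\in I}z_v$ and $\prod_{v\in I}z_v^{\langle m,v\rangle+1}$, times nonvanishing $T_I$-invariant functions.

Let $\mathcal B(F)=\operatorname{Im}\sum_i\overline{\partial_{p_i}F}\,\partial_{\theta_i}F$ be the Poisson bracket of the real and imaginary parts of $F$. On the zero set it is unchanged by unimodular factors, so it is defined there for sections. If it is positive there, the zero set is a symplectic submanifold. In a chart,
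$$\mathcal B(F)=\mathcal B_I(F)+\tfrac12\sum_{v\in I}\big(|\partial_{z_v}F|^2-|\partial_{\bar z_v}F|^2\big),\tag{1}$$
where $\mathcal B_I$ is the bracket in the variables along the stratum. For real functions $f_m(p)$,
$$\mathcal B\Big(\sum f_me_m\Big)=\sum_{j,m}f_j\,\partial_jf_m\cos(\theta_j-\theta_m).\tag{2}$$
If $\sum f_m=1$, this equals
$$\sum_{j\ne m}f_j\,(-\partial_jf_m)\big(1-\cos(\theta_j-\theta_m)\big).\tag{3}$$

A smooth family of compact symplectic submanifolds $\{F_t=0\}$ is trivialized symplectically by parallel transport. The velocity at a point is the Hamiltonian vector of $\operatorname{Im}(\bar c_1F_t)$, where $c_1=\partial_tF_t/\mathcal B(F_t)$ is frozen at that point. Our convention is $\dot p=-\partial_\theta H$, $\dot\theta=\partial_pH$.

### 3.2 The family

We use small constants $\delta\gg\delta'>0$, chosen in this order. Let $\alpha$ be a smooth convex function with $\alpha(s)=0$ exactly for $s\le-\delta$, and $\alpha(s)=s$ for $s\ge\delta$. For $y\in\mathbb R^A$, define $r(y)$ by $\sum\alpha(y_m-r)=1$, and put
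$$\xi_m=y_m-r,\qquad a_m=\alpha(\xi_m),\qquad\alpha'_m=\alpha'(\xi_m),\qquad G^0=\sum a_me_m .$$
These functions are smooth and unchanged when a constant is added to all $y_m$. We have
$$\frac{\partial a_m}{\partial y_j}=\alpha'_m\Big(\delta_{mj}-\frac{\alpha'_j}{\sum_i\alpha'_i}\Big).\tag{4}$$
Call $m$ *active* if $\xi_m\ge-2$. In that case $y_m\ge\max_jy_j-3$.

We modify $G^0$ where the phases nearly agree. Regard the $\theta_m$ as independent variables. Take a cutoff $\beta_1\geq 0$ that is $0$ on $(-\infty,-2]$ and $1$ on $[-1,\infty)$, and put
$$\mathcal V=\sum_{j,m}\beta_1(\xi_j)\beta_1(\xi_m)\big(1-\cos(\theta_j-\theta_m)\big).$$
Where $\mathcal V\le2\delta'^2$, the angle $\psi=\sum a_m\theta_m$ is defined modulo $2\pi$, using nearby lifts of the phases. Take a cutoff $\beta_2$ with values in $[0,1]$ that is $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put
$$G=G^0+\beta_2(\mathcal V/\delta'^2)\,(e^{i\psi}-G^0).$$
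On the support of the correction, $e^{i\psi}-G^0=O(\delta'^2)$, its differential is $O(\delta')$, and $d\mathcal V=O(\sqrt{\mathcal V})$. Hence $\|G-G^0\|_{C^1}=O(\delta')$.

We have $|G|\le1$, and $G$ depends only on the active variables. Put $G_m=-i\,\partial G/\partial\theta_m$. Equivariance under a common rotation of the phases gives $\sum G_m=G$.

Put $\lambda_*=2^{n+2}$. Choose $\varrho$, smooth on $(0,\infty)$, with $\varrho(\lambda)=\sqrt{\lambda/\lambda_*}$ on $[0,\lambda_*/2]$, with $\varrho'>0$ on $(0,\lambda_*)$, and with $\varrho=1$ on $[\lambda_*,\infty)$. Choose a nonincreasing cutoff $\beta_3$ that is $1$ on $[0,\lambda_*/2]$ and $0$ on $[\lambda_*,\infty)$. Define
$$h=2^{n+1}\prod_v\varrho(\lambda_v),\qquad\chi=1-\prod_{v\ne v'}\big(1-\beta_3(\lambda_v)\beta_3(\lambda_{v'})\big),\qquad\mathcal D=\sum_v\frac{\partial}{\partial\lambda_v}.$$
Substitute $y=t\,x(p)$ and $\lambda_v=tL_v(p)$, and set
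$$F_t=\chi G-h,\qquad X_t=\{F_t=0\}.$$

Let $t\ge t_0$, with $t_0$ large. On $X_t$ we have $h\le1$, so $p$ is within $O(1/t)$ of $\partial P$. By Lemma 4, the active $m$ there satisfy $x_m>2\epsilon_1$ and are polar to every $v$ with $\lambda_v\le\lambda_*$. So $F_t$ is a section, and for active $j$,
$$\partial_jF_t=t\big(\chi\,\partial_{y_j}G-G\,\mathcal D\chi+\mathcal Dh\big).\tag{5}$$
At a singular point of $\mathbb P$ only one $m$ is active, by (U). Then $|F_t|=1$ there, so $X_t$ misses the singular locus.

**Lemma 6.** The $X_t$ are symplectic submanifolds. There is a constant $C$ such that parallel transport satisfies
$$\frac{dp}{dt}=-t^{-2}\chi\sum_{m\text{ active}}\operatorname{Re}(\bar c\,G_m)\,m,\qquad\Big|\frac{dp}{dt}\Big|\le\frac C{t^2}.\tag{6}$$
Here $c=t\,\partial_tF_t/D$, and $D=\mathcal B(F_t)/t$ is given on $X_t$ by
$$D=\chi^2D_0-\chi\,\mathcal D\chi\,|G|^2+\tfrac12\mathcal D(h^2),\qquad D_0=\operatorname{Re}\sum_j\bar G_j\,\partial_{y_j}G .\tag{7}$$

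*Proof.* For active $m_0$, equation (5) gives
$$\mathcal B(F_t/e_{m_0})=tD-\operatorname{Re}\big(\bar F_t\,\partial_{m_0}(\chi G)\big)$$
on the open orbit, with $D$ as in (7). Both sides extend continuously, so (7) holds on all of $X_t$.

First replace $G$ by $G^0$. By (3) and (4), $D_0\ge0$, with strict inequality where $G^0=0$. So all three terms of (7) are nonnegative. Suppose $\chi|G^0|=h$. If at most one $\lambda_v$ vanishes, then $\mathcal D(h^2)>0$, because $h\le1$. If two vanish, then $\chi=1$ and $G^0=0$. In both cases $D>0$.

Now $D$ is a continuous function of the phases, of the $\xi_m$ truncated to $[-2,1]$, and of the $\lambda_v$ truncated to $[0,\lambda_*]$. By compactness it has a positive lower bound on the zero set, independent of $t$. For small $\delta'$ this persists along the segment from $G^0$ to $G$. Since $t\,\partial_tF_t$ is bounded, §3.1 gives (6). ∎

Let $Z_t$ be the part of $X_t$ over the faces of codimension at least two. It is the union of the sets $\{z_v=z_{v'}=G=0\}$. These are symplectic submanifolds of codimension four in $X_t$, since $D_0>0$ on them. Transport preserves each of them, because the derivatives of $F_t$ in $z_v,z_{v'}$ and their conjugates vanish there.

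Let $S_t$ be the *positive part* of $X_t$, meaning its intersection with the closure of $\{\theta=0\}$. It is given by $\theta=0$ and $h=\chi$.

## 4. Identification with the Calabi–Yau manifold

**Proposition 7.** For large $t$, $X_t$ is symplectomorphic to $(X,\omega)$. The set $S_t$ is a Lagrangian submanifold diffeomorphic to the standard $S^n$, and transport preserves the family $S_t$.

*Proof.* Fix a large $t$. We use the Guillemin–Abreu description of toric Kähler orbifolds [A]. Since $\varphi$ is smooth and convex, the potential
$$\mathsf u=\tfrac12\sum L_v(\log L_v-1)+t\varphi$$
defines a compatible complex structure, equivariantly biholomorphic to the standard one. Its monomials are $\exp(\partial_m\mathsf u+i\theta_m)$. Thus, with
$$H_0=\sum_{m\in A}\rho_me^{t\ell_m}e_m,$$
the set $\{\epsilon H_0=\rho\}$ is an algebraic anticanonical hypersurface.

Consider sections $H=\sum k_m(p)\rho_me_m$ with smooth $k_m\ge0$. Call $H$ *good* if two conditions hold:

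- at each point of $\partial P$, some $k_m\rho_m$ is positive;
- $\mathcal B_I(H)>0$ at each zero of $H$ over each proper open face $P_I^\circ$.

By (U), a good section has no zero at a singular point of $\mathbb P$.

*Step 1. For a compact family of good sections and small $\epsilon>0$, we have $\mathcal B(\epsilon H-\rho)>0$ on the zero set.*

Otherwise take a sequence of counterexamples with $\epsilon\to0$. We may assume that the sections converge, and that the points converge to a point $q$ over some $P_I^\circ$. In a chart, $\rho$ is a nonvanishing function times $\Pi=\prod_{v\in I}z_v$, and $\Pi=o(|d\Pi|)$.

If $H(q)\ne0$, then $\epsilon=O(|\Pi|)$. So $d\Pi$ dominates the differential, and (1) is positive.

If $H(q)=0$, then $\Pi=o(\epsilon)$. Also $\partial_{\bar z_v}H(q)=0$. So (1) is at least $\epsilon^2(\mathcal B_I(H)(q)-o(1))>0$. Both cases are contradictions.

*Step 2. $H_0$ is joined to $G^0$ through good sections.*

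Let $\beta$ be a nondecreasing cutoff that is $0$ below $\epsilon_1$ and $1$ above $2\epsilon_1$. Put
$$H_s=\sum_m\big((1-s)\rho_m+s\beta(x_m)\big)e^{t\ell_m}e_m,\qquad0\le s\le1.$$
At a point over $\partial P$, let $x_*=\max x_m>3\epsilon_1$. The terms with $x_m\le2\epsilon_1$ have $C^1$-size $O(te^{2\epsilon_1t})$. The other terms are $f_me_m$, where $f_me^{-tx_m}$ is bounded below and bounded in $C^1$, uniformly in $s$ and $t$. By (2) and Lemma 4(c), at a zero of $H_s$,
$$\mathcal B_I(H_s)=t\sum f_m^2+O(e^{2tx_*}).$$
This is positive for large $t$.

Multiplication by a positive function of $p$ preserves goodness. So we may replace $H_1$ by a section equal to $\sum b_me_m$ near $\partial P$, where
$$b_m=\beta(x_m)e^{tx_m}\Big/\sum_j\beta(x_j)e^{tx_j}.$$
If $j\ne m$ and $b_j>0$, then $\partial_ja_m\le0$ and $\partial_jb_m\le0$. The second inequality is strict if $b_m>0$. Also $a_m>0$ implies $b_m>0$. At a zero, two terms with positive coefficients have different phases. So (3) shows that the segment from $\sum b_me_m$ to $G^0$ consists of good sections.

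*Step 3. The isotopy.*

The function $\rho/h$ is smooth and positive on $P$. By Steps 1 and 2, the hypersurface $\{\epsilon H_0=\rho\}$ is smooth and is isotopic, through symplectic submanifolds of the smooth locus, to $\{\epsilon G^0=h\}$. Next replace $\epsilon$ by $(1-s)\epsilon+s\chi$, and then move $G^0$ linearly to $G$. The proof of Lemma 6 shows that these zero sets are symplectic too.

The smooth anticanonical hypersurfaces missing the singular locus form a connected family. Cohomologous Kähler forms are isotopic, by Moser's theorem. Hence $X_t\cong(X,\omega)$.

All the hypersurfaces in our isotopy are invariant under the antisymplectic involution $\theta\mapsto-\theta$, and transport commutes with it. The positive part is closed in the fixed locus. It is also open, in the total space of the family. This is clear in the open orbit. It meets the boundary only where a single $z_v$ vanishes and $\chi=0$. There the equation forces $z_v\ge0$ at nearby real points.

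So the positive parts are Lagrangian submanifolds, and transport preserves them. The first one is $\{y\in N_{\mathbb R}:\epsilon\sum e^{\langle m,y\rangle-t\nu_m}=1\}$. For small $\epsilon$ this is the smooth boundary of a convex body. ∎

## 5. The limit map

Identify $(X,Z,S)$ with $(X_{t_0},Z_{t_0},S_{t_0})$, and let $\Phi_t:X\to X_t$ be parallel transport. By (6), the limit
$$f_0=\lim_{t\to\infty}p\circ\Phi_t:X\to\partial P$$
exists and is continuous, and $|f_0-p\circ\Phi_t|\le C/t$. At least two $m$ are active along $Z_t$, so $f_0(Z)\subset\Gamma$.

### 5.1 Local symmetry

Fix $b\in C^\circ_{I,\sigma}$. Choose a neighbourhood $U$ of $b$ in $P$ and a time $t_1$ such that, over $U$ and for $t\ge t_1$:

- only elements of $\sigma$ are active, and $x_m>\epsilon_1$ for $m\in\sigma$;
- $\lambda_v>\lambda_*$ for $v\notin I$.

After increasing $t_1$, every trajectory with limit near $b$ lies over $U$ for $t\ge t_1$.

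Over $U$, the function $F_t$ is $T_\sigma$-invariant. So $T_\sigma$ acts on a neighbourhood of $f_0^{-1}(b)$, independently of $t\geq t_1$, and preserves $f_0$. Let $\pi_\sigma:M_{\mathbb R}\to M_{\mathbb R}/\operatorname{span}\sigma$ be the projection. By (6),
$$\pi_\sigma f_0=\pi_\sigma\, p\,\Phi_t\qquad(t\ge t_1).\tag{8}$$
So $\pi_\sigma f_0$ is smooth there, and it is the moment map of the action. These actions are compatible for different $b$.

If $I=\{v\}$, then $\chi=0$ over $U$. So $X_t$ is the toric divisor there, and transport is stationary. Near this fibre, $f_0$ is the moment map of a free action of $T/T_{\{v\}}$.

If $\sigma=\{m\}$, then $F_t=\chi e_m-h$. The map $\pi_\sigma$ is a local chart of $\partial P$ at $b$, since $\langle m,I\rangle=-1$. By monotonicity of $h$ and $\chi$, each nearby line in the direction $m$ contains exactly one point of $U$ with $h=\chi$. So the nearby fibres of $f_0$ are free orbits of the $n$-torus $T_{\{m\}}$.

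In both cases each fibre is a Lagrangian torus that meets $S$ once. The intersection is transverse, because the involution fixes $S$ and inverts the torus.

### 5.2 The flat zone

Call a point of $X_t$ over $U$ *flat* if its phases $\theta_m$, $m\in\sigma$, lie in an arc of length less than $\delta'/(n+1)$. Near such a point $F_t=\chi e^{i\psi}-h$, so $h=\chi$ on $X_t$. Equation (6) becomes
$$\frac{dp}{dt}=\frac1t\,\frac{\partial_t(h^2-\chi^2)}{\mathcal D(h^2-\chi^2)}\sum a_mm.\tag{9}$$
The right side is a smooth function of $(t,p)$ alone.

Where $\chi=0$, transport is stationary. Elsewhere $\operatorname{Re}c=t\,\partial_t(\chi-h)/D\le0$. For $j\in\sigma$, up to a term independent of $j$,
$$\frac{d\theta_j}{dt}=\frac{\chi\operatorname{Re}c}{t}\,\alpha'_j\Big(\theta_j-\frac{\sum\alpha'_m\theta_m}{\sum\alpha'_m}\Big).$$
So the length of the arc does not increase, and flat points stay flat while they remain over $U$. By (9), a flat point $(p,\theta)$ with limit near $b$ has the same limit as $(p,0)\in S_t$.

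### 5.3 The singular fibres

**Proposition 8.** Statements 4 and 5 of Theorem 1 hold for $f_0$. For $b\in\Gamma$, the fibre $f_0^{-1}(b)$ meets $S$ once, and every point of $f_0^{-1}(b)\setminus Z$ eventually becomes flat.

*Proof. Step 1: an autonomous system.* By (8), at time $t\ge t_1$ the fibre lies over the slice
$$p=b+t^{-1}\sum_{m\in\sigma}y_mm.$$
By Lemma 4(c), $y_m=t(x_m(p)-x_m(b))$. So these $y_m$ agree with the earlier ones up to a common constant. For every $v\in I$ we have $\lambda_v=L:=-\sum y_m$.

The bound $h\le1$ forces $L\le\lambda_*/4$. Hence
$$\chi=1,\qquad h=(L/L_1)^\gamma,\qquad\gamma=\tfrac{k+1}2\ge1,\qquad L_1=2^{-(n+1)/\gamma}\lambda_*\ge2.$$
Thus $F=G(y,\theta)-h(L)$ does not involve $t$. With a dot for $d/ds$, where $s=\log t$, transport is
$$\dot y_j=y_j-\operatorname{Re}(\bar c\,G_j),\qquad\dot\theta_j=\operatorname{Im}(\bar c\,\partial_{y_j}F),\qquad c=D^{-1}\sum y_j\partial_{y_j}F.\tag{10}$$

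This is a flow on the quotient $W$ of the slice $\{F=0\}$ by $T_\sigma$. Where $L=0$, only the phase differences are defined, and their equations hold by continuity. The quotient map is a principal bundle over $\{L>0\}$, with group $T_\sigma$. It is also one over $\{L=0\}$, with group $T_\sigma/(T_\sigma\cap T_I)$ of dimension $n-l-k$. The symplectic form restricts on the slice to $t^{-1}\bar\omega$, where $\bar\omega=\sum dy_j\wedge d\theta_j$. So the flow multiplies $\bar\omega$ by $e^s$.

Let $\Lambda\subset W$ be the set of points with bounded forward orbit. Such an orbit, started at a large time, is a trajectory converging to $b$. Conversely, a trajectory converging to $b$ satisfies $|\sum y_mm|\le C$. So for all large $t$, the set $\Phi_t(f_0^{-1}(b))$ is the preimage of $\Lambda$. In particular, $\Lambda$ is compact and invariant in both time directions. The part of the fibre in $Z$ corresponds to $\Lambda_0=\Lambda\cap\{L=0\}$. Put $\Lambda_+=\Lambda\setminus\Lambda_0$.

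*Step 2: $\xi_j>\delta$ on $\Lambda$ for all $j\in\sigma$.* Put $E=\sum\alpha'_me_m/\sum\alpha'_m$ and $h'=dh/dL$. Note that $1\le\sum\alpha'_m\le l+1$. Both $\xi\alpha'(\xi)$ and $\alpha(\xi)\alpha'(\xi)$ equal $\alpha(\xi)+O(\delta)$. For small $\delta'$, equation (4) therefore gives
$$D=1-h\operatorname{Re}E+hh'+O(\delta),\qquad\sum y_j\partial_{y_j}F=G-E-Lh'+O(\delta).\tag{11}$$
The function $1-h+hh'$ has a positive lower bound on $[0,L_1]$. So $c$ is bounded independently of $\delta$, and
$$1-h\operatorname{Re}c=\frac{1-h^2+(1+L)hh'}{1-h\operatorname{Re}E+hh'}+O(\delta)$$
has a positive lower bound independent of small $\delta$. From $\dot r=\sum\alpha'_m\dot y_m/\sum\alpha'_m$ we get
$$\dot\xi_j=\xi_j-a_j\operatorname{Re}(\bar ce_j)-\frac{1-h\operatorname{Re}c}{\sum\alpha'_m}+O(\delta).\tag{12}$$
For small $\delta$, this is negative whenever $\xi_j\le\delta$. But $\dot\xi_j=0$ at a minimum of $\xi_j$ on $\Lambda$. This proves the claim.

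So near $\Lambda$ we have $a_j=\xi_j$ and $E=a_*\sum e_j$, where $a_*=1/(l+1)$. A point of $W$ there is determined by $a$ and by the class $\vartheta\in\mathbb T^l$ of its phases. Where $G=G^0$, the errors in (11) and (12) vanish. We obtain
$$c=-\frac{E+(\gamma-1)G}D,\qquad\dot\theta_j=\operatorname{Im}(\bar ce_j)+(\text{a term independent of }j),\tag{13}$$
and, from $\dot L=L+h\operatorname{Re}c$,
$$D\dot L=L+h^2-(L+1)h\operatorname{Re}E\ \ge\ (L-h)(1-h).\tag{14}$$

*Step 3: the set $\Lambda_+$.* At flat points near $\Lambda$ we have $L=L_1$, and (10) is exactly
$$\dot a_j=(1+L_1)(a_j-a_*),\qquad\dot\vartheta=-L_1\vartheta.\tag{15}$$

We need an estimate near $\vartheta=0$ that is uniform in $\delta'$. Derivatives of $G-G^0$ of order $i\le2$ in $\vartheta$, and of any fixed order in $a$, are $O(|\vartheta|^{2-i})$, uniformly in $\delta'$. So $c$ is uniformly Lipschitz and equals $-L_1$ at $\vartheta=0$. Also
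$$\partial_{y_j}F-\partial_{y_m}F=i(\theta_j-\theta_m)+O(|\vartheta|^2),$$
and the error has differential $O(|\vartheta|)$. Hence $\dot\vartheta=-L_1\vartheta+O(|\vartheta|^2)$, and the Jacobian of the vector field in $(a,\vartheta)$ is
$$\begin{pmatrix}(1+L_1)\,\mathrm{Id}&O(1)\\0&-L_1\,\mathrm{Id}\end{pmatrix}+O(|\vartheta|).$$

So there is $\delta_0>0$, independent of $\delta'$, with two properties.

(i) An orbit in $\Lambda$ that enters $\{|\vartheta|<\delta_0\}$ stays there, and $\vartheta\to0$.

(ii) Two points of $\Lambda\cap\{|\vartheta|<\delta_0\}$ with the same $\vartheta$ coincide.

For (ii), the form of the Jacobian shows that the difference of the two orbits stays in a narrow cone $|\Delta\vartheta|\le\epsilon|\Delta a|$. In that cone $|\Delta a|$ grows exponentially unless it is zero.

Take $\delta'$ so small that $G=G^0$ near $\Lambda$ when $|\vartheta|\ge\delta_0/2$. Suppose an orbit in $\Lambda_+$ never enters $\{|\vartheta|<\delta_0\}$. Then $1-h$ is bounded below along it, because all $a_j>\delta$. Since $h\le L/2$, (14) makes $L$ unbounded, which is impossible. So every orbit in $\Lambda_+$ becomes flat.

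By (15), the flat part of $\Lambda$ is exactly the convex open set of flat $\vartheta$, with all $a_j=a_*$. Its backward images exhaust $\Lambda_+$. Hence $\Lambda_+\cong\mathbb R^l$, and its preimage is $T_\sigma\times\mathbb R^l$. The fibre has exactly one point with $\theta=0$, namely the one over
$$p=b-\frac{a_*L_1}t\sum_{m\in\sigma}m.\tag{16}$$

*Step 4: the set $\Lambda_0$.* Here $G=0$, $D=1$ and $c=-E$. So $\vartheta$ follows the Kuramoto flow, and
$$\dot a_j=\big(1+\operatorname{Re}(\bar Ee_j)\big)a_j-a_*.\tag{17}$$
Since $G=0$, the phases never approach each other. So $\Lambda_0$ projects into $K_l$.

This projection is injective. For two solutions $a,\tilde a$ over the same $\vartheta(s)$, the bounded ratio $(\tilde a_j-a_j)/a_j$ has logarithmic derivative $a_*/a_j\ge a_*$ unless it vanishes.

The Kuramoto flow is an ascending gradient flow of $|E|^2$. A point with $E=0$ is a minimum, so no other orbit accumulates there. There are finitely many other critical points. At each we may assume $e_j=\varepsilon_j=\pm1$, with $\sum\varepsilon_j>0$. The Hessian is a negative multiple of $\sum\varepsilon_j\theta_j^2$ restricted to $\sum\varepsilon_j\theta_j=0$, which is nondegenerate. The stable manifold has dimension $\#\{j:\varepsilon_j=1\}-1$.

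Thus $K_l$ is the union of $\{E=0\}$ and finitely many stable manifolds of dimension at most $l-1$. Its complement, the basin of $0$, is a dense open cell. For $l=1$, $K_l$ is a point. For $l=2$, it consists of two minima joined by three arcs: $(0,\phi,-\phi)$ with $2\pi/3<\phi<4\pi/3$, and its permutations.

By (17), the part of $\Lambda_0$ over $\{E=0\}$ is $\{y=0,\ E=0\}$. This is a real algebraic set of dimension at most $l-1$, and $\bar\omega$ vanishes on its strata.

By injectivity and compactness, every other orbit in $\Lambda_0$ converges to one of finitely many rest points. These are hyperbolic: the system is triangular, and the eigenvalues from (17) are $1\pm|E|>0$. Their stable manifolds in $\{L=0\}$ lie in $\Lambda_0$, so they have dimension at most $l-1$. They are embedded, since $|E|^2$ is a strict Lyapunov function on $\Lambda_0$. They are isotropic, since the flow contracts their tangent vectors and expands $\bar\omega$. Taking preimages proves statement 4.

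*Step 5: if $k=1$ or $l=1$, then $\vartheta:(\Lambda,\Lambda_0)\to(\mathbb T^l,K_l)$ is a homeomorphism of pairs.*

Let $l=1$. The symmetry $(y_0,y_1,\theta_0,\theta_1)\mapsto(y_1,y_0,-\theta_1,-\theta_0)$ shows that the circle $\{a_0=a_1\}$ is invariant. It is compact, so it lies in $\Lambda$. It contains $\Lambda_0$ and the flat part of $\Lambda$, so it equals $\Lambda$.

Let $k=1$, so that $\gamma=1$. By (13), outside $\{|\vartheta|<\delta_0/2\}$ the phases follow the Kuramoto flow up to a change of time. By Step 3, in particular (ii), $\Lambda_+$ injects into the basin $\mathbb T^l\setminus K_l$. The image is open, by invariance of domain. It is closed in the basin, because $\Lambda$ is compact and $\Lambda_0$ maps to $K_l$. So it is the whole basin. The basin is dense, so $\Lambda\to\mathbb T^l$ is a continuous bijection.

Now send $[\theta]\in T/T_{\{v\}}$ to the point $(y(\vartheta),\theta)$ of the fibre, choosing the representative $\theta$ with $G\ge0$. This representative is unique if $\vartheta\notin K_l$. Over $K_l$ we have $L=0$, and $T_I$ acts trivially. The map is a continuous surjection, and it makes exactly the identifications in statement 5. ∎

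### 5.4 A smooth structure on the base

The map $f_0|_S:S\to\partial P$ is a continuous bijection, hence a homeomorphism. Use it to transfer the cells and the maps $\pi_\sigma$ to $S\cong S^n$. Put $g=(f_0|_S)^{-1}f_0:X\to S$.

**Proposition 9.** The map $g$ has the following properties. Here $C=C^\circ_{I,\sigma}$ is any open cell of $\Gamma$.

**(P1)** $g$ is continuous and $g|_S=\mathrm{id}$. On $X\setminus Z$ it is a smooth submersion with Lagrangian fibres.

**(P2)** $C$ is a smooth submanifold of $S$. The map $\pi_\sigma$ is a smooth submersion near $C$ and an immersion on $C$. Near $g^{-1}(C)$, the map $g$ is $T_\sigma$-invariant, and $\pi_\sigma g$ is the moment map.

**(P3)** Let $b\in C$, and let $w_1,\dots,w_l$ complete $\pi_\sigma$ to coordinates at $b$. The Hamiltonian flows of the $w_i\circ g$ and the action of $T_\sigma$, applied to $b\in S$, give a diffeomorphism $\mathbb R^l\times T_\sigma\to g^{-1}(b)\setminus Z$.

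*Proof.* Over the complement of $\Gamma$, (P1) follows from §5.1. A point of $g^{-1}(\Gamma)\setminus Z$ is flat at some time $t$, and then it lies in the open orbit. Near it, $X_t=\{h=\chi,\ \psi=0\}$. By §5.2, $\Phi_tg\Phi_t^{-1}$ is the projection $(p,\theta)\mapsto(p,0)$ there. This proves (P1).

By (16), $\Phi_t(C)$ is locally a translate of the cell in $\partial P$. A tangent vector of that cell lying in $\operatorname{span}\sigma$ has equal coefficients with sum zero, so it vanishes. Also, $S_t$ is transverse to each $m\in\sigma$, since $\mathcal Dh>0$. With (8), this proves (P2).

At time $t$, the $w_i\circ g$ are functions of $p$ near the flat part of the fibre. So their flows are translations in $\theta$. The flat part is therefore the diffeomorphic image of $\Omega_t\times T_\sigma$, for a convex neighbourhood $\Omega_t$ of $0\in\mathbb R^l$. By (15), $\Omega_t=(t/t_1)^{L_1}\Omega_{t_1}$. These sets exhaust $\mathbb R^l$, and the flat parts exhaust $g^{-1}(b)\setminus Z$. ∎

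Since $C$ is contractible, (P2) gives a tubular neighbourhood with coordinates
$$(u,\mu,w)\in C\times\mathbb R^k\times\mathbb R^l,$$
in which $(u,\mu)$ and $\pi_\sigma$ are locally smooth functions of each other. We take these tubes thin. Tubes around different cells of the same dimension are disjoint and miss the lower skeleton. Their normal discs shrink to points at the frontier of the cell.

From now on we change only $w\circ g$, inside such tubes, and $T_\sigma$-invariantly. This preserves continuity. It also preserves (P2) at every cell $C_{I',\sigma'}^\circ$ in the frontier, because $\sigma\subset\sigma'$.

## 6. The cells of codimension two

Let $C=C^\circ_{I,\sigma}$, with $I=\{v,v'\}$ and $\sigma=\{m,m'\}$. Put $Y=x_m-x_{m'}$.

**Lemma 10.** Over a set $U$ as in §5.1, the map $(\pi_\sigma p,Y)$ on $X_t$ is a submersion with Lagrangian fibres off $Z_t$. Along $Z_t$ it has nondegenerate focus–focus singularities.

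*Proof.* The components Poisson commute on $X_t$, because $Y$ is $T_\sigma$-invariant. As covectors on $M_{\mathbb R}$, their differentials span the annihilator of $m+m'$. So at a critical point there is a nonzero $\zeta\in N_{\mathbb R}$, with $\langle m+m',\zeta\rangle=0$, whose generating vector is symplectically orthogonal to $X_t$. That vector is the Hamiltonian vector of $\operatorname{Im}(\bar c_1F_t)$ for some $c_1\in\mathbb C$.

Suppose $h>0$. Then $c_1\ne0$. By (5), $\partial_{m+m'}F_t=2t(\mathcal Dh-G\,\mathcal D\chi)>0$, so $c_1$ is real. The vector has no $p$-component, so $\operatorname{Re}G_m=\operatorname{Re}G_{m'}=0$. This contradicts $G_m+G_{m'}=G>0$.

Suppose that only $z_v$ vanishes. The generating vector has no $z_v$-component, while $\partial_{z_v}F_t\ne0=\partial_{\bar z_v}F_t$. So $c_1=0$ and $\zeta\in\mathbb Rv$. This contradicts $\langle m+m',v\rangle=-2$.

Near $Z_t$, write $e_{m'}/e_m=-e^{i\phi}$. Then $G/e_m=tY-i\phi/2$, up to higher order terms in $(Y,\phi)$. The equation of $X_t$ says that this equals $z_vz_{v'}$ times a nonvanishing function. So the transverse Hessian of $Y$ is $\operatorname{Re}(c_2z_vz_{v'})$ with $c_2\ne0$. One component of $\pi_\sigma p$ is $|z_v|^2-|z_{v'}|^2$, up to a constant. The other $n-2$ components have independent differentials along $Z_t$, since the stabilizer in $T_\sigma$ is one-dimensional. This is the nondegenerate focus–focus condition. ∎

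We now stop the transport at a finite time that depends on $u$. Choose a smooth function $\tau:C\to[t_0,\infty)$ tending to infinity at the frontier. For $q$ over the tube, put
$$\widetilde Y(q)=Y\big(p(\Phi_{\tau}q)\big),\qquad\tau=\tau\big(u(g(q))\big).$$
This is smooth by (P2). All the requirements below are locally uniform lower bounds on $\tau$, so they can be met.

By Lemma 10, $(u\circ g,\mu\circ g,\widetilde Y)$ is a Lagrangian submersion off $Z$, with focus–focus singularities on $Z$. The variation of $\tau$ is harmless. Indeed, $\tau$ is constant on the levels of $\pi_\sigma g$, and for each large $t$ the function $Yp\Phi_t$ vanishes to second order along $Z$.

The map is invariant under the involution, so its restriction to $S$ is a local diffeomorphism. Thus $\widetilde Y|_S$ is strictly monotone in $w$, and $(u,\mu,\widetilde Y)$ are coordinates on the tube.

Define $g'(q)$ to be the point of the tube with coordinates $(u(gq),\mu(gq),\widetilde Y(q))$. Such a point exists:

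- Over the outer half of the tube, §5.1 shows that $p\Phi_\tau$ is constant on the fibres of $g$ when $\tau$ is large. So $g'=g$ there.
- Over the inner half, move $p(\Phi_\tau q)$ in the direction $-(m+m')$ until $h=\chi$. This takes a distance $O(1/\tau)$. It gives a point of $S_\tau$ with the same $\pi_\sigma$ and $Y$, whose limit is within $O(1/\tau)$ of $f_0(q)$.

The fibres over $C$ are unchanged, by the case $l=1$ of Step 5 in §5.3.

Let $q\notin Z$ lie over the frontier of $C$. A neighbourhood of $q$ is flat from some time on, and $\tau\to\infty$ at the frontier. So §5.2 gives $g'=g$ near $q$.

Do this for every $(n-2)$-cell of $\Gamma$, and call the result $g$ again. It satisfies (P1), and it satisfies (P2) and (P3) for the cells of dimension at most $n-3$. It is smooth outside $Z\cap g^{-1}(\Gamma^{(n-3)})$, where $\Gamma^{(d)}$ is the $d$-skeleton. It also satisfies statement 3 of Theorem 1.

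## 7. Smoothness over the smaller cells

Composing $g$ with a very flat homeomorphism of the base would make it smooth, but it would make whole fibres critical. We shall apply such a homeomorphism only near $Z$. The next lemma provides the Lagrangian interpolation.

**Lemma 11.** For each $l\ge1$ there are $c_0\in(0,1)$ and a smooth family of maps $Q_\eta:\mathbb R^l\times\mathbb R^l\to\mathbb R^l$, $0<\eta\le1$, with the following properties.

(a) Each $Q_\eta(\cdot,\vartheta)$ is a diffeomorphism fixing $0$. The level sets of $Q_\eta$ are Lagrangian for $dw\wedge d\vartheta$.

(b) $Q_\eta(w,\vartheta)=w$ if $|w|\ge1$, or $|\vartheta|\le1$, or $\eta=1$.

(c) For $|\vartheta|\ge4$, $Q_\eta(w,\vartheta)=\Psi_\eta(w)$ does not depend on $\vartheta$. If $\eta\le1/2$ and $|w|\le c_0$, then $\Psi_\eta(w)=\varepsilon(\eta)w$. Here $0<\varepsilon(\eta)\le1$, and $\varepsilon(\eta)\to0$ as $\eta\to0$.

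(d) Every derivative of $Q$ in $(\eta,w,\vartheta)$ is bounded on $\{0<\eta\le1,\ |w|\le1\}$.

*Proof.* The notation in this proof is local to it. Choose smooth monotone functions $\mathsf p,\mathsf b,\mathsf q$ with values in $[0,1]$ such that:

- $\mathsf p(x)=x$ on $[0,\frac12]$, and $\mathsf p=1$ on $[1,\infty)$;
- $\mathsf b=1$ on $[0,\frac12]$, and $\mathsf b=0$ on $[1,\infty)$;
- $\mathsf q=0$ on $(-\infty,0]$, $\mathsf q(x)=\exp(-x^{-1/4})$ for small $x>0$, and $\mathsf q=1$ on $[1,\infty)$.

Put $\tau=1/\eta-1$ and $r_j=2-1/j$. Define
$$H(\rho,r)=\rho r+2c_0\,r\,\mathsf b(\rho)\Big[\sum_{j\ge1}e^{-\sqrt j}\,\mathsf q(\tau-j)\,\mathsf q(r-r_j)\,\mathsf p(e^j\rho)+\mathsf q(\tau)\,\mathsf q(r-3)\,\mathsf p(e^\tau\rho)\Big].$$
The sum is finite for each $\tau$.

For $u,\vartheta\in\mathbb R^l$, put $\rho=|u|$, $r=|\vartheta|$ and $\hat u=u/\rho$. The function $\Sigma(u,\vartheta)=H(\rho,r)\,u\cdot\vartheta/(\rho r)$ is smooth. Consider
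$$w=\partial_\vartheta\Sigma=\mathsf A\,\hat u_\parallel+\mathsf B\,\hat u_\perp,\qquad\mathsf A=\partial_rH,\quad\mathsf B=H/r,$$
where the components are parallel and perpendicular to $\vartheta$.

For small $c_0$ we have $\partial_\rho\mathsf A,\partial_\rho\mathsf B\ge\frac12$, since only the terms containing $\mathsf b'$ are negative. So $u\mapsto w$ takes concentric spheres to strictly nested ellipsoids. It is linear near $0$, and it is the identity for $\rho\ge1$. Its Jacobian determinant is
$$(\mathsf B/\rho)^{l-2}\Big(\partial_\rho\mathsf A\cdot\frac{\mathsf B}\rho\,|\hat u_\parallel|^2+\partial_\rho\mathsf B\cdot\frac{\mathsf A}\rho\,|\hat u_\perp|^2\Big)>0.\tag{18}$$
So it is a diffeomorphism. Let $u=Q_\eta(w,\vartheta)$ be its inverse. The level sets of $Q_\eta$ are graphs of exact forms. This proves (a) and (b).

For $r\ge4$, $H/r$ does not depend on $r$. If moreover $\tau\ge1$ and $\rho\le e^{-\tau}/2$, it is linear in $\rho$, with slope at least $\max(1,2c_0e^\tau)$. This proves (c).

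For (d), fix a point with $\rho\le1$. Put
$$J=\min\{\tau,\ -\log\rho,\ 1/(2-r)\},$$
where the last entry is $\infty$ if $r\ge2$. Freeze $J$, and use the variable $U=e^Ju$, so that $|U|\le1$.

At this point, every derivative of $w$ in $(\tau,U,\vartheta)$ is bounded independently of the point. For the terms with $j\le J$ this is clear. A term with $j>J$ contributes only if $J=-\log\rho$. In that case $|U|=1$, and $\mathsf p(e^j\rho)\hat u=U/|U|$ nearby. The same alternative applies to the last term. Moreover, unless $J=\tau$, the derivatives involving $\tau$ are $O(e^{-\sqrt\tau})$.

Suppose $J\ge4$, and take $j=\lfloor J\rfloor-2$. Then $e^j\rho<\frac12$, $\mathsf q(\tau-j)=1$, and $r-r_j\ge J^{-2}$. This one term shows that each of $\partial_\rho\mathsf A$, $\partial_\rho\mathsf B$, $\mathsf A/\rho$, $\mathsf B/\rho$ is at least a constant times $e^{J-2\sqrt J}$. By (18),
$$\det(\partial w/\partial U)\ge\text{const}\cdot e^{-2l\sqrt J}.$$
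This also holds for $J<4$, by the lower bound $\frac12$.

By implicit differentiation, the derivatives of order $i$ of $Q=e^{-J}U$ in $(\tau,w,\vartheta)$ are $O(e^{-J+C_i\sqrt J})$. So they are bounded. Those involving $\tau$ are $O(e^{-\sqrt\tau})$, whether or not $J=\tau$. Since $\partial_\eta=-(1+\tau)^2\partial_\tau$, (d) follows. ∎

We use descending induction on $d=n-3,\dots,0$. Assume that:

- $g$ satisfies (P1);
- $g$ satisfies (P2) and (P3) for the cells of dimension at most $d$;
- $g$ is smooth outside $Z\cap g^{-1}(\Gamma^{(d)})$.

Let $C$ be an open $d$-cell of $\Gamma$, and put $Z_C=Z\cap g^{-1}(C)$. We write $u,\mu,w$ also for their compositions with $g$.

**Charts.** Start at a point of $S$ in the tube. Apply the commuting Hamiltonian flows of the $w_i$ for times $\vartheta_i$, and then an element of $T_\sigma$. By (P3) and compactness, for any smooth $R:C\to(0,\infty)$ this gives an embedded chart
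$$\{|\mu|,|w|\le2\varsigma(u),\ |\vartheta|\le5R(u)\}\times T_\sigma\hookrightarrow X\setminus Z,$$
provided the positive function $\varsigma$ is small enough. Since $S$ is Lagrangian, the symplectic form restricts to $dw\wedge d\vartheta$ on each level of $(u,\mu)$.

Choose such pairs $(R_j,\varsigma_j)$ of smooth functions, with $R_{j+1}=5R_j$ and $\varsigma_{j+1}\le c_0\varsigma_j/4$. Put
$$N_j=\{|\mu|,|w|\le\varsigma_j\}\setminus\{\text{points of the $j$-th chart with }|\vartheta|<R_j\}.$$
These are nested neighbourhoods of $Z_C$. By (P3), their intersection is $Z_C$. Taking $R_1$ large and then $\varsigma_1$ small, we can arrange that
$$\operatorname{dist}(q,Z)<\operatorname{dist}\big(g(q),\Gamma^{(d-1)}\big)\qquad\text{for }q\in N_1.\tag{19}$$
This condition is empty when $d=0$.

**One modification.** Let $\beta$ be a cutoff with values in $[0,1]$ that is $0$ on $[0,\frac14]$ and $1$ on $[1,\infty)$. Given a constant $\eta_j\in(0,1]$, put $\eta=\eta_j+(1-\eta_j)\beta(|\mu|^2/\varsigma_j^2)$. Over the tube define
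$$W_j=\begin{cases}\varsigma_j\,Q_\eta(w/\varsigma_j,\ \vartheta/R_j)&\text{in the $j$-th chart},\\[2pt]\varsigma_j\,\Psi_\eta(w/\varsigma_j)&\text{elsewhere}.\end{cases}$$
By Lemma 11, $W_j$ is $T_\sigma$-invariant and smooth off $Z_C$. It equals $w$ outside $N_j$. If $\eta_j\le\frac12$, it equals $\varepsilon_jw$ near $N_{j+1}$, where $\varepsilon_j=\varepsilon(\eta_j)$.

Off $Z$, the map $(u,\mu,W_j)$ is a submersion with Lagrangian fibres. This holds because $\eta$, $R_j$ and $\varsigma_j$ are constant on the levels of $(u,\mu)$.

**Passing to the limit.** Exhaust $C$ by compact sets $C_j$. The closure of $N_j\setminus N_{j+1}$ over $C_j$ is compact and misses $Z_C$. By Lemma 11(d), the $C^j$-norm of $W_j$ on it has a bound $M_j$ that is *independent of $\eta_j$*. Choose $\eta_j\le\frac12$ so small that $\varepsilon_jM_{j+1}\le1/j$. Define
$$w'=\begin{cases}w&\text{outside }N_1,\\ \varepsilon_1\cdots\varepsilon_{j-1}W_j&\text{on }N_j\setminus N_{j+1},\\0&\text{on }Z_C.\end{cases}$$
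The pieces fit together smoothly off $Z_C$. The function $w'$ and all its derivatives tend to zero at each point of $Z_C$. So $w'$ is smooth.

Let $g'=(u,\mu,w')$ over the tube, and $g'=g$ elsewhere. By (19), $g'=g$ near every point of $g^{-1}(\Gamma^{(d-1)})\setminus Z$. Also $g'=g$ on $S$. So, once this is done for all $d$-cells, the inductive assumptions hold for $d-1$.

**The fibres keep their form.** The fibres over $C$ are unchanged, because $w'=0$ exactly where $w=0$.

Near $Z\setminus Z_C$ only the maps $\Psi_\eta$ occur. So there $g'=\Psi\circ g$, for a homeomorphism $\Psi$ of $S$ that is the identity on $C$ and outside the tube, and is a diffeomorphism off $\overline C$. Replace the cells by their images under $\Psi$. The singularities over the larger cells are then unchanged.

Locally over the complement of $\overline C$, the map $g'$ is the result of finitely many modifications. Moving their parameters $\eta_j$ to $1$, last one first, joins that result to $g$. All maps on this path are submersions off $Z$. Near $Z$ they equal $g$ followed by a diffeomorphism of the tube. After undoing these diffeomorphisms, the path is constant near $Z$, and Ehresmann's lifting argument trivializes it. So $g'^{-1}(\Psi(b))$ is the image of $g^{-1}(b)$ under a diffeomorphism that is the identity near $Z$.

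**Proof of Theorem 1.** Let $f:X\to S\cong S^n$ be the map obtained at the end of the induction. It is smooth everywhere, it is a Lagrangian submersion off $Z$, and $S$ is a section. Every point of $Z$ is critical, because the moment map component $|z_v|^2-|z_{v'}|^2$ is critical there and factors smoothly through $f$.

We have $f(Z)\subset\Gamma$. Equality holds because $\Lambda_0$ contains the nonempty set $\{y=0,\ E=0\}$. Over the connected set $S\setminus\Gamma$, the map $f$ is a proper submersion, and outside the tubes its fibres are the tori of §5.1. This proves statements 1 and 2. Statement 3 comes from §6, and statements 4 and 5 from Proposition 8. ∎

## 8. Duality

**Proof of Theorem 2.** By Lemma 5, both bases are regular cell complexes whose face poset is the set of polar pairs, ordered by reverse inclusion. So there is a homeomorphism matching their cells.

The complement of $\Gamma$ deformation retracts onto a compact subset, and we choose all tubes disjoint from that subset. So the local system $H_1(X_b,\mathbb Z)$ can be computed from $f_0$.

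Let $U_v$ be the union of the open cells with $I=\{v\}$. Let $U_m$ be the union of those with $\sigma=\{m\}$. These open sets cover the complement of $\Gamma$. The only overlaps are the cells $U_v\cap U_m$ with $\langle m,v\rangle=-1$. By §5.1, the first homology groups of the fibres are:

| | over $U_v$ | over $U_m$ |
|---|---|---|
| $X$ | $N/\mathbb Zv$ | $m^\perp\subset N$ |
| $X^\vee$ | $v^\perp\subset M$ | $M/\mathbb Zm$ |

On an overlap, the gluing maps are the natural isomorphisms $m^\perp\to N/\mathbb Zv$ and $v^\perp\to M/\mathbb Zm$. The pairing of $M$ with $N$ is perfect in each column and is compatible with these maps. So the two local systems are dual.

By the Arnold–Liouville theorem, the sections identify each regular fibre with $H_1(\cdot,\mathbb R)/H_1(\cdot,\mathbb Z)$. Hence the torus bundles are dual. ∎

The same table gives the monodromy around the cell with $I=\{v,v'\}$ and $\sigma=\{m,m'\}$. It is the map $\zeta\mapsto\zeta+\langle m',\zeta\rangle(v-v')$ on $m^\perp$, as in [R1]. It is never trivial, so no part of $\Gamma$ is removable.

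**Proof of Corollary 3.** (a) Projective space satisfies (U). By the Lefschetz theorem, every Kähler class on $X$ is a multiple of the hyperplane class. Here $\Delta$ is a dilated standard simplex, which has a regular unimodular triangulation, the standard alcove triangulation. Restrict it to $\partial\Delta$, and take $\nu=1+\epsilon\cdot(\text{its height function})$ with $\epsilon$ small. The resulting $P^\vee$ defines a smooth toric variety.

(b) Such polytopes $P,P^\vee$ exist for every $\Delta$ [B]. If the face dual to $I$ is not a vertex, then $I$ lies in a face of dimension at most two. Its convex hull contains no other lattice point, so it is a unimodular simplex. It lies at height one, so it is part of a basis. Thus (U) holds on both sides.

The edges of $\Gamma$ have $(k,l)=(1,1)$, and the vertices have $(k,l)=(1,2)$ or $(2,1)$. Each vertex is trivalent, because a triangle has three edges. Statement 5 of Theorem 1 and the descriptions of $K_1$ and $K_2$ give types I, II and III respectively. ∎

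For the quintic, there are $10\cdot25$ vertices of type II and $10\cdot5$ of type III. This gives the expected Euler number $50-250=-200$.
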